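\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ind}{\mathbf 1}
\newcommand{\pLZ}{p_{\mathrm{LZ}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[Landau--Zener diffusion for random matrices]{Avoided crossings and Landau--Zener diffusion for slowly driven random matrices}
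\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilkinson predicted in 1988 that a slowly driven chaotic quantum system moves through its spectrum by independent Landau--Zener transitions. The predicted rate is proportional to the power $3/2$ of the driving speed under time-reversal symmetry, and to its square otherwise. This picture is derived from the Schr\"odinger equation, in the kinetic limit, for the path $A\cos t+B\sin t$ through two independent GOE or GUE matrices. First, the narrow avoided crossings near a given bulk level are shown to converge to a Poisson process, which also gives the limit law of the minimum of a gap along the path. Second, the mean transition probabilities are shown to converge to those of a simple random walk with Wilkinson's rate. For the GOE only the ensemble average is taken. For the GUE the duration is also averaged, over a window of vanishing relative length.
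\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the standard random matrix model for a complex quantum system that depends on an external parameter. Let $A$ and $B$ be independent $N\times N$ matrices with density proportional to $\exp(-\beta N\tr A^2/4)$, real symmetric for $\beta=1$ (GOE) and complex Hermitian for $\beta=2$ (GUE). Set
\[
H(t):=A\cos t+B\sin t,
\]
with eigenvalues $\lambda_1(t)\le\dots\le\lambda_N(t)$ and unit eigenvectors $e_1(t),\dots,e_N(t)$. Moving the parameter at speed $1/T$ gives the propagator
\begin{equation}\label{eq:schr}
i\partial_tU_T(t)=T\,H(t)U_T(t),\qquad U_T(0)=1.
\end{equation}
Almost surely the eigenvalue curves do not meet. For fixed $N$ and $T\to\infty$, the adiabatic theorem \cite{kato} then says that the system stays on its initial level. For large $N$, however, neighbouring curves come very close to each other at some places, called narrow avoided crossings. See \cite{zak23} for a survey of this model.

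We address two problems. The first is to find the joint law of the narrow avoided crossings, which is a question on the extremes of the stationary processes $\lambda_{k+1}-\lambda_k$. The second is to describe the solution of \eqref{eq:schr} at the speed where these crossings begin to cause transitions.

Throughout, we fix $L\in(0,\pi)$ and consider $t\in[0,L]$; beyond that range the path repeats itself up to sign. Let $\gamma_l$ be the $l/N$-quantile of the semicircle law on $[-2,2]$. We fix labels $j=j_N$ with $\gamma_j\to E\in(-2,2)$, and put
\[
\rho:=\frac{\sqrt{4-E^2}}{2\pi},\qquad \eps:=N^{-1/(2\beta)},\qquad\text{so that}\quad \eps^\beta\sqrt N=1.
\]

\subsection{Review of Wilkinson's theory}
Wilkinson \cite{w88,w89,w90} gave a heuristic treatment of both problems. In our normalization it reads as follows.
\medskip

\noindent(i) \emph{Density of narrow crossings.} Near a narrow crossing the gap is a hyperbola, with minimum $\eps a/N$ and asymptotic slope $b/\sqrt N$. A first-moment computation gives the mean number of crossings, per gap and per unit of $t$, as
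\begin{equation}\label{eq:Lambda}
\Lambda(da,db):=\begin{cases}
\dfrac{\pi\rho^2}{24}\,b^2e^{-b^2/8}\,da\,db,&\beta=1,\\[2mm]
\dfrac{\pi^{3/2}\rho^3}{12}\,a\,b^3e^{-b^2/4}\,da\,db,&\beta=2.
\end{cases}
\end{equation}

\noindent(ii) \emph{Diffusion by independent transitions.} Write $T=N^{3/2+1/\beta}/\theta$. By the Landau--Zener formula \cite{zener}, an isolated crossing causes a transition with probability
\[
\pLZ(a,b):=\exp\Big(-\frac{\pi a^2}{2\theta b}\Big).
\]
Assume that the crossings are independent, that no transitions occur between them, and that probabilities can be added instead of amplitudes. Then the level performs a random walk, which jumps to each neighbour at the rate
\begin{equation}\label{eq:rate}
r:=\int\pLZ\,d\Lambda=\begin{cases}
2^{-5/4}\pi\,\Gamma(3/4)\,\rho^2\,\theta^{1/2},&\beta=1,\\
\pi\rho^3\,\theta,&\beta=2.
\end{cases}
\end{equation}
The rate per unit of physical time is $r/T$, which is proportional to $T^{-1-\beta/2}$. Dissipation is therefore Ohmic for the GUE and follows an anomalous power $3/2$ for the GOE.
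\medskip

These predictions are supported by simulations \cite{w90,lovas}. The assumptions in (ii) are not automatic: under periodic driving, for instance, the picture of independent transitions can fail \cite{machida}. We know of no previous derivation of it from \eqref{eq:schr}.

The closest rigorous results are of three kinds. Hagedorn \cite{hagedorn} and Joye \cite{joye} proved the Landau--Zener formula for one crossing of two levels that are uniformly separated from the rest of the spectrum. For a single matrix, the smallest gaps have a Poisson limit, by Ben Arous and Bourgade \cite{bab} for the GUE, Feng, Tian and Wei \cite{ftw} for the GOE, and Bourgade \cite{bourgade} for smooth Wigner matrices. For families of matrices, decorrelation of eigenvectors and of eigenvalue statistics on the scale of the mean spacing was proved in \cite{ces,cehk,kolupaiev}. The distribution of avoided crossings has been studied by a two-level surmise \cite{zk}.

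\subsection{Overview of main results}
Theorem~\ref{thm:poisson} states that the narrow crossings of the gaps near level $j$ converge to independent Poisson processes with intensity $dt\,\Lambda(da,db)$. In particular, for $x>0$,
\begin{equation}\label{eq:mingap}
\lim_{N\to\infty}\PP\Big(N^{1+1/(2\beta)}\min_{t\in[0,L]}(\lambda_{j+1}(t)-\lambda_j(t))>x\Big)=\exp(-c_\beta Lx^\beta),
\end{equation}
with $c_1=\pi\sqrt{2\pi}\,\rho^2/6$ and $c_2=\pi^{3/2}\rho^3/3$.

Our main result, Theorem~\ref{thm:walk}, concerns the transition probabilities
\[
P_N(m;T):=|\ip{e_{j+m}(L)}{U_T(L)e_j(0)}|^2,\qquad m\in\Z,
\]
which we set to zero if $j+m\notin[1,N]$. For the GOE it gives, for every $\theta>0$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\EE\,P_N(m;N^{5/2}/\theta)=e^{-2rL}I_m(2rL),
\end{equation}
where $I_m$ is the modified Bessel function. The right-hand side is the law at time $L$ of the random walk in (ii). For the GUE the same limit holds at $T\sim N^2/\theta$, after averaging $T$ over a window that need only be long compared with the Heisenberg time $N$. With this averaging we also obtain, for both ensembles, a limit theorem in which no expectation over $A$ and $B$ is taken. These are kinetic limits: the number of transitions is of order one, with an arbitrary mean $2rL$. We do not treat speeds at which that number grows like a power of $N$.

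The proof of the Poisson limit has the outline familiar from extremes of stationary processes \cite{pickands,berman}. We identify the tangent process at an extreme value, count extremes by sojourn times, and exclude nearby pairs. The difficulty is to prove independence at scales far below the mean spacing. We do this by closing a single gap at a single time. At macroscopically distant times this operation moves the eigenvalues by roughly $N^{-1}$ mean spacings, much less than $\eps$. It therefore lets us replace a gap of size $\eps$ by a gap of small fixed size, to which known results apply. Log-concavity shows that the replacement preserves the constant in \eqref{eq:Lambda}.

For the dynamics, a second-order adiabatic expansion controls all the wider crossings together. Interference is then removed by the dynamical phases, which are nondegenerate because the limiting crossing times have a joint density.

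Section~\ref{sec:prelim} collects estimates on gaps and eigenvectors. Section~\ref{sec:tangent} describes one narrow crossing. Section~\ref{sec:poisson} proves the Poisson limit, and Section~\ref{sec:walk} the convergence to the random walk.

\section{Preliminaries on the Gaussian ensembles}\label{sec:prelim}

We work in microscopic units. With $t=\tau/\sqrt N$, and a dot for $d/d\tau$, set
\begin{gather*}
\cH(\tau):=NH(t),\qquad \mu_l(\tau):=N\lambda_l(t),\qquad u_l(\tau):=e_l(t),\qquad g_l:=\mu_{l+1}-\mu_l,\\
V_{ml}:=\ip{u_m}{\dot\cH u_l},\qquad b_k:=\big((V_{kk}-V_{k+1,k+1})^2+4|V_{k,k+1}|^2\big)^{1/2}.
\end{gather*}
The process $\cH$ is stationary and $\ddot\cH=-\cH/N$. For fixed $\tau$, the matrix $\dot\cH(\tau)$ is independent of $\cH(\tau)$ and has the law of $\sqrt NB$. Hence $b_k(\tau)$ is independent of $\cH(\tau)$. Its law $\nu$ is that of the norm of $\beta+1$ independent centered Gaussians of variance $4/\beta$. In this notation
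\begin{equation}\label{eq:Lambda2}
\Lambda(da,db)=\tfrac16\pi^\beta\rho^{\beta+1}\,a^{\beta-1}da\;b\,\nu(db).
\end{equation}

Statements that single out time $0$ will be used at other times by stationarity. In proving them we pass to the eigenbasis of $A$. Then $u_m(0)$ is the $m$th coordinate vector, and $B$ keeps its law and its independence from $A$.

A label $k$ is \emph{local} if $k-j$ does not depend on $N$. It is a \emph{bulk} label if $\alpha N\le k\le(1-\alpha)N$, where $\alpha>0$ is fixed so that $2\alpha N\le j\le(1-2\alpha)N$. An event is \emph{overwhelming} if its complement has probability $O(N^{-c})$ for every $c$. All estimates are meant for large $N$.

We use three known results on random matrices.
\begin{itemize}
\item[(F1)] \emph{Rigidity} \cite[Theorem 2.2]{eyy}. Let $\hat m:=\min(m,N+1-m)$. For each $\kappa>0$, the event that $|\mu_m(0)-N\gamma_m|\le N^\kappa(N/\hat m)^{1/3}$ for all $m$ is overwhelming.
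\item[(F2)] \emph{The law of a single gap} (\cite[Theorem 2.2]{ey}, together with the classical result for averaged gaps). For local $k$, $\rho g_k(0)$ converges in law to the Gaudin--Mehta distribution. This distribution has mean one and a continuous density $p_\beta$, with $p_\beta(s)\sim\beta\pi^2s^\beta/6$ as $s\downarrow0$ \cite{mehta}.
\item[(F3)] \emph{Relaxation} \cite[Sections 1.4 and 3]{bourgade}. Let two solutions of
\[
dx_k=\sqrt{\frac2{\beta N}}\,dB_k+\Big(\frac1N\sum_{l\ne k}\frac1{x_k-x_l}-\frac{x_k}2\Big)ds
\]
start from independent copies of the spectrum of $A$ and use the same Brownian motions. At any fixed time $s\in(0,1)$, their gaps at a bulk label differ by $o(1/N)$ in probability.
\end{itemize}

Fix a local label $k$. Let $\cR$ be the $\sigma$-field generated by $B$ (in the eigenbasis of $A$), by $\mu_k(0)+\mu_{k+1}(0)$, and by the $\mu_l(0)$ with $l\ne k,k+1$. Write the conditional density of $g_k(0)$ given $\cR$ as $x^\beta D(x)$, and set
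\[
d_N(x):=\EE D(x),\qquad d(x):=x^{-\beta}\rho\,p_\beta(\rho x),\qquad d(0):=\beta\pi^2\rho^{\beta+1}/6.
\]

\begin{Lem}\label{lem:density}
The function $D$ is nonincreasing, and $d_N(x)\to d(x)$ for every $x\ge0$, including $x=0$. The variables $g_k(0)$ are uniformly integrable in $N$.
\end{Lem}
\begin{proof}
The ordered eigenvalues have density proportional to
\[
e^{-\beta\sum_l\mu_l^2/(4N)}\prod_{l<m}(\mu_m-\mu_l)^\beta\,\ind_{\{\mu_1\le\dots\le\mu_N\}}.
\]
Remove the factor $(\mu_{k+1}-\mu_k)^\beta$ and write $\mu_k=y-x/2$, $\mu_{k+1}=y+x/2$. What remains is log-concave. It is also nonincreasing in $x$, because $(\mu_l-\mu_k)(\mu_l-\mu_{k+1})=(\mu_l-y)^2-x^2/4$. So $D$ and $d_N$ are nonincreasing, and $d_N$ is log-concave on $[0,\infty)$ by Pr\'ekopa's theorem on marginals \cite{prekopa}.

Monotonicity and (F2) give the convergence for $x>0$. For $\delta>0$,
\[
d_N(\delta)\le d_N(0)\le d_N(\delta)^2/d_N(2\delta).
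\]
Letting $N\to\infty$ and then $\delta\downarrow0$ gives $d_N(0)\to d(0)$. Finally, the densities $x^\beta d_N(x)$ are log-concave and tight, so they have uniform exponential tails.
\end{proof}

We record three consequences. First,
\begin{equation}\label{eq:repulsion}
\PP(g_k(0)\le x)\le Cx^{\beta+1},\qquad x>0,
\end{equation}
with the same constant $C$ for all local $k$. Second, if $\min_{[0,\ell]}g_k\le x$, then either $g_k(0)\le2x$ or $\int_0^\ell|\dot g_k|\ind_{\{g_k\le2x\}}d\tau\ge x$. Since $|\dot g_k|\le b_k$, Markov's inequality gives
\begin{equation}\label{eq:hit}
\PP\Big(\min_{[0,\ell]}g_k\le x\Big)\le C(x^{\beta+1}+\ell x^\beta).
\end{equation}
Third, monotonicity gives $D(\delta)\le3\delta^{-\beta-1}$. So for every event $\cA$ and every $\delta>0$,
\begin{equation}\label{eq:UI}
\EE[D(0);\cA]\le d_N(0)-d_N(\delta)+3\delta^{-\beta-1}\PP(\cA).
\end{equation}

The next lemma uses the device of removing one row and column, as in \cite{esy,ntv}.

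\begin{Lem}\label{lem:row}
{\rm(i)} Let $\cH_0$ be a deterministic matrix of the same symmetry type as $B$. The gaps and eigenvectors of $\cH_0+\sigma\sqrt NB$ satisfy, for all $l,m$, $x>0$ and $p\in(0,1]$,
\[
\PP\big(g_l\le x,\ |u_l(m)|^2\ge p\big)\le Cp^{-2}(x/|\sigma|)^{\beta+1}.
\]
{\rm(ii)} For all $l$ and $x>0$, $\PP(\mu_{l+2}(0)-\mu_l(0)\le x)\le Cx^{3\beta}$.
\end{Lem}
\begin{proof}
Let $\mu_i',u_i'$ be the eigenvalues and eigenvectors of the minor without row and column $m$. Let $h$ be the $m$th column without its diagonal entry. The eigenvalue equation for $u_l$ gives
\begin{equation}\label{eq:minor}
|\ip{u_i'}{h}|\,|u_l(m)|\le|\mu_i'-\mu_l|.
\end{equation}

In (i), interlacing gives $\mu_l\in[\mu_l'-x,\mu_l']$, so $|\ip{u_l'}h|\le x/\sqrt p$. Given the minor, this has probability at most $C(x/(|\sigma|\sqrt p))^\beta$. Now fix $h$ as well. Then $\mu_l$ is a nondecreasing Lipschitz function of the diagonal entry, with derivative $|u_l(m)|^2$. The values of that entry for which $\mu_l\in[\mu_l'-x,\mu_l']$ and $|u_l(m)|^2\ge p$ therefore form a set of measure at most $x/p$. The entry has density at most $C/|\sigma|$, and (i) follows.

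In (ii), the event $|u_l(1)|^2\ge1/N$ is independent of the spectrum, and its probability is bounded below. On this event, $\mu_{l+2}-\mu_l\le x$ implies $\mu_{l+1}'-\mu_l'\le x$ and, by \eqref{eq:minor}, $|\ip{u_i'}h|\le x\sqrt N$ for $i=l,l+1$. Given the minor, the $\ip{u_i'}h/\sqrt N$ are independent standard Gaussians. Thus the probability in (ii) is at most $Cx^{2\beta}\PP(\mu_{l+1}'-\mu_l'\le x)$. The same argument applied to the minor bounds the last probability by $Cx^\beta$.
\end{proof}

Set $\vp:=N^{1/10000}$ and $K:=N^{1/200}$. Overlap bounds like (b) and (c) below are known in greater generality \cite{benigni,cehk}. We include a short proof for the Gaussian case.

\begin{Lem}\label{lem:Omega}
Almost surely the spectrum of $\cH(\tau)$ is simple for all $\tau$. There is an overwhelming event $\Omega$ on which this holds, and in addition:
\begin{itemize}
\item[(a)] $|\mu_m(\tau)-N\gamma_m|\le\vp(N/\hat m)^{1/3}$ and $|V_{ml}(\tau)|\le\vp$ for all $\tau,m,l$;
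\item[(b)] $|\ip{u_m(0)}{u_l(\tau)}|^2\le\vp/\tau^2$ for all $m$, all bulk $l$ and $|\tau|\le L\sqrt N$;
\item[(c)] $\sum_{|m-l|>K^3}|\ip{u_m(0)}{u_l(\tau)}|^2\le1/2$ for all bulk $l$ and $|\tau|\le K$.
\end{itemize}
\end{Lem}
\begin{proof}
Lemma~\ref{lem:row}(i) with $p=1/N$ gives $\PP(\min_lg_l(0)\le x)\le N^Cx^2$ for $x\le1$. Take a union bound over a grid of mesh proportional to $x$ and let $x\downarrow0$. This shows that the spectrum almost surely stays simple along any Lipschitz path whose marginals have the law of $\cH(0)$. The event $\|A\|+\|B\|\le5$ is overwhelming, so the same union bound gives more. For every $c$, with probability $1-O(N^{-c})$, all gaps of $\cH$ stay above $N^{-C(c)}$, and the spectral projections are then Lipschitz with a polynomial constant. It therefore suffices to prove slightly stronger bounds for each fixed $\tau$.

For fixed $\tau$, (a) follows from (F1) and Gaussian tails. For (b) and (c), write $\cH(\tau)=\cH(0)\cos t+\sigma\sqrt NB$, where $\sigma=\sqrt N\sin t$ and $|\sigma|\asymp|\tau|$. Let $\kappa>0$ be small, $z:=\mu_l(\tau)+iN^{2\kappa}$ and $G:=(\cH(\tau)-z)^{-1}$. Then $|u_l(m)|^2\le\im z\,\im G_{mm}$, and
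\[
\frac1{G_{mm}}=\cH_{mm}(\tau)-z-\sigma^2\Sigma,\qquad \Sigma:=\sum_i\frac{|\zeta_i|^2}{\mu_i'-z},
\]
where the $\zeta_i=\ip{u_i'}h/\sigma$ are independent standard Gaussians. With overwhelming probability, $\max_i|\zeta_i|^2\le N^{\kappa/2}$ and $\sum_{|i-l|\le N^{2\kappa}}|\zeta_i|^2\ge N^{2\kappa}$. Interlacing and (F1) then give $\im\Sigma\ge c$ and $|\Sigma|\le N^\kappa$. So $|G_{mm}|\le C/\sigma^2$, which proves (b).

If $|\tau|\le K$ and $|m-l|>K^3$, then (F1) at times $0$ and $\tau$ gives $|1/G_{mm}|\ge c|m-l|-CN^{2\kappa}K^2\ge c|m-l|/2$. Since $\im G_{mm}=(\im z+\sigma^2\im\Sigma)|G_{mm}|^2$, we get $|u_l(m)|^2\le CN^{4\kappa}K^2/|m-l|^2$. Summing over $m$ proves (c).
\end{proof}

On $\Omega$ we have $\|\cH\|\le3N$, $|\dot g_l|\le2\vp$, and $g_l\le C\vp$ for local $l$. Moreover, for $|y-N\gamma_j|\le\sqrt N$ and $0<x\le1$,
\begin{equation}\label{eq:count}
\#\{m:|\mu_m-y|\le1\}\le C\vp,\qquad \sum_{m:\,|\mu_m-y|\ge x}\frac1{|\mu_m-y|}\le\frac{C\vp}x.
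\end{equation}
We write $\Gamma_l:=1+\sum_{m\ne l}|\mu_m-\mu_l|^{-1}$.

\section{The tangent process at a narrow crossing}\label{sec:tangent}

A \emph{crossing} with label $k$ is a local minimum $\tau_*$ of $g_k$ that lies in $\cT:=[0,L\sqrt N]$. Its \emph{width} and \emph{slope} are
\[
a:=g_k(\tau_*)/\eps,\qquad b:=\sqrt{g_k(\tau_*)\ddot g_k(\tau_*)}.
\]
Fix $n,M\ge1$ and let $\cK:=\{k:|k-j|\le n\}$. In this section $o(1)$ is bounded by a deterministic sequence tending to zero.

\begin{Prop}\label{prop:tangent}
There are events $\cG_\eta\subset\Omega$, with $\lim_{\eta\downarrow0}\liminf_N\PP(\cG_\eta)=1$, on which the following holds whenever $k\in\cK$, $\tau_0\in\cT$ and $g_k(\tau_0)\le M\eps$.
\begin{itemize}
\item[(a)] We have $g_{k\pm1}(\tau_0)\ge\eps^{3/4}/2$ and $b_k(\tau_0)\in[\eta,1/\eta]$.
\item[(b)] There is a crossing $\tau_*$ with label $k$ and width $a\le g_k(\tau_0)/\eps$ within distance $2M\eps/\eta$ of $\tau_0$. No other crossing with label $k$ lies within $\eps^{4/5}$ of $\tau_*$. Uniformly for bounded $s$,
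\[
\eps^{-1}g_k(\tau_*+\eps s)=\sqrt{a^2+b^2s^2}+o(1),\qquad b_k(\tau_*+\eps s)=b+o(1).
\]
\end{itemize}
\end{Prop}

We first reduce to two levels by Kato's parallel transport \cite{kato}. Let $\boldsymbol\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices.

\begin{Lem}\label{lem:two}
Suppose that $\Omega$ holds, $k$ is local and $g_{k\pm1}(\tau_0)\ge\eps^{3/4}/2$. For $|\tau-\tau_0|\le\eps^{4/5}$ there are smooth isometries $F(\tau)$ from $\mathbb C^2$ onto the span of $u_k(\tau),u_{k+1}(\tau)$, and vectors $X(\tau)\in\R^3$, such that
\[
F^*\cH F=\tfrac12(\mu_k+\mu_{k+1})+\tfrac12X\cdot\boldsymbol\sigma,\qquad |X|=g_k,\qquad|\dot X|=b_k,
\]
and $\|\dot F\|+|\ddot X|\le C\vp^3\eps^{-3/4}$. In particular, on this interval,
\begin{equation}\label{eq:linear}
\dot X(\tau)=\dot X(\tau_0)+o(1).
\end{equation}
\end{Lem}
\begin{proof}
Since $\vp\eps^{4/5}=o(\eps^{3/4})$, we have $g_{k\pm1}\ge\eps^{3/4}/4$ on the whole interval. Let $\Pi$ be the projection onto the span, and solve $\dot F=\dot\Pi F$ with $F(\tau_0)=(u_k,u_{k+1})$. Then $F$ is an isometry onto the range of $\Pi$, and $\Pi\dot F=0$. So the derivative of $F^*\cH F$ is $F^*\dot\cH F$, which gives $|\dot X|=b_k$. For $l=k,k+1$,
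\[
\dot\Pi u_l=\sum_{m\ne k,k+1}\frac{V_{ml}}{\mu_l-\mu_m}u_m.
\]
By \eqref{eq:count}, the columns of $\dot F$ have $\ell^1$ norm at most $C\vp^2\eps^{-3/4}$ in the basis $(u_m)$. The second derivative of $F^*\cH F$ is $\dot F^*\dot\cH F+F^*\dot\cH\dot F+F^*\ddot\cH F$, so its norm is at most $C\vp^3\eps^{-3/4}$. Finally, $\vp^3\eps^{4/5-3/4}\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tangent}]
Apply Lemma~\ref{lem:row}(ii) on a grid of mesh $\eps^{3/4}/\vp$. The probability that $\Omega$ holds and $\mu_{l+2}-\mu_l\le\eps^{3/4}$ somewhere in $\cT$, for some $|l-j|\le n+1$, is at most
\[
C\sqrt N\vp\,\eps^{3(3\beta-1)/4}=C\vp\,\eps^{(5\beta-3)/4}\to0.
\]
We exclude this event, which gives the first part of (a). By \eqref{eq:hit}, we can also exclude that $g_k\le M\eps$ within distance $1$ of an endpoint of $\cT$.

Suppose that $b_k(\tau_0)\notin[\eta,1/\eta]$. Using \eqref{eq:linear} for $|\tau-\tau_0|\le\eps/(1+b_k(\tau_0))$, we obtain
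\[
\int_\cT(1+b_k)\,\ind_{\{g_k\le(M+2)\eps,\ b_k\notin[2\eta,1/(2\eta)]\}}\,d\tau\ge\eps.
\]
By \eqref{eq:repulsion}, the left-hand side has mean at most $C_M\,\eps\int_{[2\eta,1/(2\eta)]^c}(1+b)\,\nu(db)$. Markov's inequality completes (a).

Given (a), for $|\tau-\tau_0|\le\eps^{4/5}$ we have $|X|\le C_\eta\eps^{4/5}$, and hence
\[
\frac{d^2}{d\tau^2}\frac{g_k^2}2=|\dot X|^2+X\cdot\ddot X=b_k(\tau_0)^2+o(1).
\]
The first derivative of $g_k^2/2$ at $\tau_0$ has modulus at most $M\eps\,b_k(\tau_0)$. So there is a unique critical point $\tau_*$, and it lies within $2M\eps/\eta$ of $\tau_0$. Repeat the argument with $\tau_*$ in place of $\tau_0$. At $\tau_*$ we have $X\perp\dot X$ and $b^2=|\dot X|^2+o(1)$, so (b) follows from \eqref{eq:linear}.
\end{proof}

\section{Poisson limit of narrow crossings}\label{sec:poisson}

Consider the point process
\[
\xi_N:=\sum_{\text{crossings}}\delta_{(k-j,\ \tau_*/\sqrt N,\ a,\ b)}
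\]
on $\Z\times[0,L]\times[0,\infty)\times[0,\infty]$, with the vague topology.

\begin{Thm}\label{thm:poisson}
As $N\to\infty$, $\xi_N$ converges in law to a Poisson process $\xi$ whose intensity is the product of counting measure, Lebesgue measure and $\Lambda$. Moreover, \eqref{eq:mingap} holds.
\end{Thm}

The proof rests on three lemmas. Fix $k\in\cK$. Let $\cH^0$ be the path obtained by replacing $\mu_k(0)$ and $\mu_{k+1}(0)$ by their average, keeping $B$ fixed, and let $g_l^0$ be its gaps. These gaps are $\cR$-measurable.

\begin{Lem}\label{lem:close}
On $\Omega$, for local $l$ and $K\le|\tau|\le L\sqrt N$,
\[
|g_l(\tau)-g_l^0(\tau)|\le\vp^5/\tau^2.
\]
\end{Lem}
\begin{proof}
Let $\Pi_0$ be the projection onto the span of $u_k(0),u_{k+1}(0)$. We have $\cH^0(\tau)=\cH(\tau)+\Xi$, where $\Xi=\Pi_0\Xi\Pi_0$ and $\|\Xi\|\le C\vp$. For $s\in[0,1]$, let $y(s)$ be the $l$th eigenvalue of $\cH(\tau)+s\Xi$. Then $|y(s)-\mu_l(\tau)|\le C\vp$. Let $x$ be the distance from $y(s)$ to the spectrum of $\cH(\tau)$. If $x>0$, the eigenvalue equation, Lemma~\ref{lem:Omega}(b) and \eqref{eq:count} give
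\[
1\le\|\Xi\|\sum_m\frac{\|\Pi_0u_m(\tau)\|^2}{|\mu_m(\tau)-y(s)|}\le C\vp\Big(\frac{\vp^2}{\tau^2\min(x,1)}+\frac1N\Big).
\]
The term $1/N$ accounts for the labels outside the bulk. Thus the continuous curve $y(s)$ stays in the $C\vp^3/\tau^2$-neighbourhood of the spectrum. By \eqref{eq:count}, this neighbourhood meets $[\mu_l-1/2,\mu_l+1/2]$ in a set of measure at most $C\vp^4/\tau^2<1/2$. Hence $|y(1)-y(0)|\le C\vp^4/\tau^2$. The same holds for $l+1$.
\end{proof}

The second lemma excludes clusters of crossings. For $S>0$ and $h\in(0,L]$, let $\cI$ be the event that
\[
l\in\cK,\quad|\tau|\le h\sqrt N,\quad g_l(\tau)\le M\eps\qquad\Longrightarrow\qquad l=k,\quad|\tau|\le S\eps.
\]
Let $\cI(\tau_0)$ be the same event with the time origin moved to $\tau_0$. Define
\[
\QQ(\cA):=\eps^{-\beta-1}\PP(\cA\cap\{g_k(0)\le M\eps\}).
\]
By \eqref{eq:repulsion}, this measure has bounded total mass.

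\begin{Lem}\label{lem:isolated}
For every $\delta>0$ there are $S$ and $h$ such that $\limsup_N\QQ(\cI^c)\le\delta$.
\end{Lem}
\begin{proof}
We have $\QQ(\Omega^c)\to0$, so we work on $\Omega\cap\{g_k(0)\le M\eps\}$. For $\cA\in\cR$ we have $\QQ(\cA)\le M^{\beta+1}\EE[D(0);\cA]$. By \eqref{eq:UI} and Lemma~\ref{lem:density}, it follows that
\begin{equation}\label{eq:contig}
\text{for $\cA_N\in\cR$, $\ \limsup_N\QQ(\cA_N)$ is small whenever $\limsup_N\PP(\cA_N)$ is.}
\end{equation}
We treat three ranges of $\tau$.
\medskip

\noindent(i) $|\tau|\le\eps^{4/5}$. Let $\cA$ be the event that $b_k(0)\le\eta$, or that $g_l^0(0)\le2\eps^{3/4}$ for some $l\ne k$ with $|l-j|\le n+1$. Then $\cA\in\cR$. Since $g_l^0(0)\ge g_l(0)$ for $l\neq k$, we have $\PP(\cA)\le\nu([0,\eta])+o(1)$, and \eqref{eq:contig} applies for small $\eta$. Outside $\cA$, these gaps $g_l$ start above $\eps^{3/4}$, so they stay above $M\eps$ in this range. By \eqref{eq:linear}, $g_k(\tau)\ge\eta|\tau|/2-M\eps$. We may therefore take $S=4M/\eta$.
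\medskip

\noindent(ii) $\eps^{4/5}\le|\tau|\le K$. If $g_l(\tau)\le M\eps$, then $g_l\le3\vp\eps$ at the nearest point of $\eps\Z$ in the direction of $0$. At that point, Lemma~\ref{lem:Omega}(c) provides $m$ with $|m-l|\le K^3$ and $|u_l(m)|^2\ge1/(6K^3)$. Condition on $A$ and apply Lemma~\ref{lem:row}(i) with $|\sigma|\asymp|\tau|$. Summing over $l$, $m$ and the grid, the contribution to $\QQ(\cI^c)$ is at most
\[
CK^9\sum_{i\ge\eps^{-1/5}/2}(\vp/i)^{\beta+1}\le CK^9\vp^3N^{-1/10}\to0.
\]

\noindent(iii) $K\le|\tau|\le h\sqrt N$. Let $\cA\in\cR$ be the event that $g_l^0(\tau)\le M\eps+\vp^5/\tau^2$ for some $l\in\cK$ and some $\tau$ in this range. By Lemma~\ref{lem:close}, a violation of $\cI$ in this range implies $\cA$. By the same lemma, on $\cA\cap\Omega$ we have $g_l(\tau)\le M\eps+2\vp^5/\tau^2$ for some such $l$ and $\tau$, whatever the value of $g_k(0)$. Apply \eqref{eq:hit} to the ranges $\ell\le|\tau|\le2\ell$, with $\ell=2^iK\le h\sqrt N$. This gives
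\[
\PP(\cA)\le\PP(\Omega^c)+C\sum_\ell\ell\,(M\eps+2\vp^5\ell^{-2})^\beta\le C_{n,M}(h+\vp^{10}/K)+o(1).
\]
Since $\vp^{10}/K\to0$, \eqref{eq:contig} applies for small $h$.
\end{proof}

The third lemma is a law of large numbers on the scale of the mean spacing. In integrals over $t$, all processes are evaluated at $\tau=t\sqrt N$.

\begin{Lem}\label{lem:LLN}
Let $\chi$ be bounded and Lipschitz, and let $W\in C_c^\infty((0,\infty))$ or $W\equiv1$. For $0\le t_1<t_2\le L$,
\[
\int_{t_1}^{t_2}\chi(g_k)W(b_k)\,dt\to(t_2-t_1)\,\nu(W)\int_0^\infty\chi(x)x^\beta d(x)\,dx\qquad\text{in }L^2.
\]
Moreover, $\sup_{t\le L}|\int_0^tg_k\,dt'-t/\rho|\to0$ in probability.
\end{Lem}
\begin{proof}
The mean converges by (F2). Write the integrand as $\nu(W)\chi(g_k)+Y^\circ(t)$, where $Y^\circ:=\chi(g_k)(W(b_k)-\nu(W))$. After splitting $[t_1,t_2]$ into short intervals, it suffices to show that the autocovariance of each term tends to zero at every fixed lag $0<t\le\min(L,1/2)$. Set $\tau=t\sqrt N$.

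The pair $(A,H(t))$ is distributed as a stationary matrix Ornstein--Uhlenbeck process at times $0$ and $s$, where $e^{-s/2}=\cos t$. The eigenvalues of that process solve the equation in (F3). So $g_k(\tau)$ can be coupled, with error $o(1)$ in probability, to a variable independent of $g_k(0)$. This settles the first term.

For the second term, let $\zeta$ be the $2\times2$ block of $\sqrt NB$ with labels $k,k+1$. Let $\EE_\zeta$ denote integration over $\zeta$ alone. Then $\EE_\zeta Y^\circ(0)=0$, and
\[
|\EE Y^\circ(0)Y^\circ(t)|\le C\,\EE|Y^\circ(t)-\EE_\zeta Y^\circ(t)|\le C\,\EE|\nabla_\zeta Y^\circ(t)|.
\]
The last step is Pisier's inequality \cite{pisier}. It is obtained by integrating the derivative along $\zeta\cos s+\zeta'\sin s$, $0\le s\le\pi/2$, with $\zeta'$ an independent copy. This is legitimate because the spectrum stays simple along that path, as noted in the proof of Lemma~\ref{lem:Omega}.

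Let $\partial$ be the derivative in a unit direction $\Xi$ of $\zeta$. Then $\partial\cH(\tau)=\sqrt N\,\Xi\sin t$ and $\partial\dot\cH(\tau)=\Xi\cos t$. Put $o_m:=\|\Pi_0u_m(\tau)\|$. Then $\sum_mo_m^2=2$, and on $\Omega$ we have $o_m^2\le C_t\vp/N$ for bulk $m$. For $l=k,k+1$, first-order perturbation theory gives, on $\Omega$,
\[
|\partial\mu_l|\le\frac{C_t\vp}{\sqrt N},\qquad \sum_{m}|\ip{u_m}{\partial u_l}|\le\sqrt N\,o_l\sum_{m\ne l}\frac{o_m}{|\mu_m-\mu_l|}\le\frac{C_t\vp\,\Gamma_l}{\sqrt N}.
\]
Since $|V_{ml}|\le\vp$, it follows that $|\nabla_\zeta Y^\circ(t)|\le C_t\vp^2N^{-1/2}(\Gamma_k+\Gamma_{k+1})$ on $\Omega$. By \eqref{eq:count} and \eqref{eq:repulsion}, $\EE[\Gamma_l;\Omega]\le C\vp$. Without assuming $\Omega$, the gradient is at most $N^C(1+\|A\|+\|B\|)(\Gamma_k+\Gamma_{k+1})$, whose $L^{4/3}$ norm is polynomial in $N$ by \eqref{eq:repulsion}. So $\Omega^c$ is negligible, and $\EE|\nabla_\zeta Y^\circ(t)|\to0$.

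For the last statement, take $W\equiv1$ and truncate $g_k$, using its uniform integrability. Uniformity in $t$ follows from monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
We first prove tightness. Use Proposition~\ref{prop:tangent} and Lemma~\ref{lem:isolated} with $M+1$ in place of $M$. On $\cG_\eta$, each crossing with label $k\in\cK$ and width at most $M$ contributes its own interval of length $\eta\eps$ to the set $\{\tau\in\cT:g_k(\tau)\le(M+1)\eps\}$. This set has mean measure $O(\eps)$, so $(\xi_N)$ is tight.

If two such crossings lie within $h\sqrt N/2$ of each other, then $\cI(\tau)$ fails throughout their intervals. By Lemma~\ref{lem:isolated} and Markov's inequality, this has probability at most $\PP(\cG_\eta^c)+C\delta/\eta+o(1)$. Hence, for any subsequential limit $\xi$, almost surely no two points have the same time coordinate. By \eqref{eq:hit}, $\xi$ has no points at any fixed time. By Proposition~\ref{prop:tangent}, it has none with $b\in\{0,\infty\}$.

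Next we count crossings by sojourn times. Let $f(a,b)=f_0(a^2)w(b)$, where $f_0\in C_c^\infty([0,M^2))$ and $w\in C_c^\infty((0,\infty))$. Set $W(b):=bw(b)$ and
\[
\chi(x):=-\frac2\pi\int_0^\infty f_0'(x^2+y^2)\,dy,\qquad\text{so that}\qquad\int_\R\chi\big(\sqrt{a^2+s^2}\big)ds=f_0(a^2).
\]
Fix $k$ and $t_1<t_2$, and define
\[
Y_x(t):=x^{-\beta-1}\chi(g_k/x)W(b_k),\qquad \cS_N:=\int_{t_1}^{t_2}Y_\eps(t)\,dt.
\]
Since $\eps^{-\beta-1}dt=\eps^{-1}d\tau$, Proposition~\ref{prop:tangent}(b) gives
\begin{equation}\label{eq:sojourn}
\cS_N-\xi_N\big(\ind_{\{k-j\}\times[t_1,t_2]}\,f\big)\to0\qquad\text{in probability}.
\end{equation}
Moreover, $(\cS_N)$ is uniformly integrable. Indeed, the times at which $g_k\le M\eps$ and $\cI(\tau)$ holds meet any interval of length $h\sqrt N$ in a set of diameter at most $S\eps$. So they contribute at most $CS(1+L/h)$ to $|\cS_N|$. The remaining times contribute at most $C\QQ(\cI^c)$ in $L^1$.

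Now fix $t_0<t_1$. Let $q\ge0$ be continuous, with compact support in $\Z\times[0,t_0)\times[0,\infty)\times(0,\infty)$, and put $\Psi_N:=e^{-\xi_N(q)}$. If $t_1=0$, take $q=0$. We claim that
\begin{equation}\label{eq:claim}
\EE[\cS_N\Psi_N]-(t_2-t_1)\Lambda(f)\,\EE\Psi_N\to0.
\end{equation}

We begin by replacing $\Psi_N$ with a Lipschitz function of the gaps. Enlarge $n$ and $M$ so that the support of $q$ lies in $\{|m|\le n,\ a<M\}$. By tightness, we may add to $\cG_\eta$ the condition that this set contains at most $1/\eta$ points of $\xi_N$. Let $\mathbf g$ be the restriction of $(g_l)_{l\in\cK}$ to $[0,t_0\sqrt N]$.

Suppose that two realizations in $\cG_\eta$ satisfy $\|\mathbf g-\mathbf g'\|_\infty\le N^{-3/4}=o(\eps)$. By Proposition~\ref{prop:tangent}(b), the crossings of either one in the support of $q$ are matched injectively to crossings of the other, with the same hyperbola up to $o(1)$. So the two values $\Psi_N,\Psi_N'$ differ by $o(1)$. Define
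\[
\widetilde\Psi(\mathbf g):=\sup\big(\Psi_N'-N^{3/4}\|\mathbf g-\mathbf g'\|_\infty\big)_+,
\]
where the supremum is over all realizations in $\cG_\eta$. This function takes values in $[0,1]$, is $N^{3/4}$-Lipschitz, and equals $\Psi_N+o(1)$ on $\cG_\eta$. By uniform integrability, it suffices to prove \eqref{eq:claim} with $\widetilde\Psi$ in place of $\Psi_N$, for each $\eta$.

Fix $t\in[t_1,t_2]$ and move the time origin to $t\sqrt N$. By Lemma~\ref{lem:close}, with overwhelming probability $\widetilde\Psi(\mathbf g)$ is within $C\vp^5N^{-1/4}$ of $\widetilde\Psi(\mathbf g^0)$, which is $\cR$-measurable. Also, $\EE|Y_x(t)|\le C$ and
\[
\EE[Y_x(t)\mid\cR]=W(b_k)\int_0^M\chi(y)y^\beta D(xy)\,dy.
\]
Since $D$ is nonincreasing, for each fixed $\delta>0$ we get, uniformly in $t$,
\[
\big|\EE\big[(Y_\eps(t)-Y_\delta(t))\widetilde\Psi\big]\big|\le C\big(d_N(0)-d_N(M\delta)\big)+o(1).
\]
Integrate over $t$, apply Lemma~\ref{lem:LLN} to $Y_\delta$, and let $N\to\infty$ and then $\delta\downarrow0$. By Lemma~\ref{lem:density},
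\[
\EE[\cS_N\widetilde\Psi]-(t_2-t_1)\,\nu(W)\,d(0)\int_0^\infty\chi(y)y^\beta dy\;\EE\widetilde\Psi\to0.
\]
Integrating $\chi(|\cdot|)$ over $\R^{\beta+1}=\R^\beta\times\R$ in two ways gives
\[
|\mathbb S^\beta|\int_0^\infty\chi(y)y^\beta dy=|\mathbb S^{\beta-1}|\int_0^\infty f_0(a^2)a^{\beta-1}da.
\]
As $d(0)|\mathbb S^{\beta-1}|/|\mathbb S^\beta|=\pi^\beta\rho^{\beta+1}/6$, the claim follows from \eqref{eq:Lambda2}.

By \eqref{eq:sojourn}, \eqref{eq:claim} and uniform integrability, every subsequential limit satisfies
\[
\EE\big[\xi\big(\ind_{\{m\}\times[t_1,t_2]}f\big)e^{-\xi(q)}\big]=(t_2-t_1)\Lambda(f)\,\EE e^{-\xi(q)},\qquad m\in\Z.
\]
By a monotone class argument, for each $m$ and each bounded Borel set $J$ of marks, the counting process $t\mapsto\xi(\{m\}\times[0,t]\times J)$ has compensator $t\Lambda(J)$ in the filtration of $\xi$. For disjoint sets $\{m\}\times J$ these processes have unit jumps and no common jumps. By Watanabe's theorem \cite[Chapter II]{bremaud}, such counting processes with deterministic continuous compensators are independent Poisson processes. This identifies $\xi$.

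Finally, for $x\le M$ and on $\cG_\eta$, we have $\min_\cT g_j\le x\eps$ if and only if some crossing with label $j$ has width at most $x$. Since $\Lambda(a\le x)=c_\beta x^\beta$, we obtain \eqref{eq:mingap}.
\end{proof}

\section{Transition probabilities}\label{sec:walk}

\subsection{Representation of the limit random walk}
Fix $\theta>0$. Given $\xi$, declare each point $(m,t,a,b)$ \emph{active} with probability $\pLZ(a,b)$, independently. Let $Z_0=0$. At an active point $(m,t,a,b)$, if $Z_{t-}\in\{m,m+1\}$, let $Z$ jump to the other element of this pair.

For different $m$, the active times are independent Poisson processes with the rate $r$ in \eqref{eq:rate}. So $Z$ is a continuous-time simple random walk, and $\PP(Z_L=m)=e^{-2rL}I_m(2rL)$. We write
\[
P_\xi(m):=\PP(Z_L=m\mid\xi).
\]

\subsection{A kinetic limit theorem}
Let $T_N\sim N^{3/2+1/\beta}/\theta$. Let $\Delta_N\le N^{4/3}$ satisfy $\Delta_N/N\to\infty$, and set
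\[
\overline P_N(m):=\frac1{\Delta_N}\int_{T_N}^{T_N+\Delta_N}P_N(m;T)\,dT.
\]

\begin{Thm}\label{thm:walk}
{\rm(i)} For $\beta=1,2$, the pair $(\xi_N,\overline P_N)$ converges in law to $(\xi,P_\xi)$, with the second component in $\ell^1(\Z)$. In particular, $\EE\overline P_N(m)\to e^{-2rL}I_m(2rL)$ for every $m\in\Z$.

{\rm(ii)} For $\beta=1$, $\EE P_N(m;T_N)\to e^{-2rL}I_m(2rL)$ for every $m\in\Z$.
\end{Thm}

We only need values of $T$ with
\begin{equation}\label{eq:Twindow}
|T/T_N-1|\le N^{-1/2}.
\end{equation}
In microscopic units, \eqref{eq:schr} becomes $iv\dot U=\cH U$, with $v=N^{3/2}/T\sim\theta\eps^2$. Let $U(\tau'',\tau')$ be the propagator from $\tau'$ to $\tau''$.

We use the Landau--Zener formula \cite{zener} in the following form. Consider the equation $i\theta\,\partial_sc=\frac12(a\sigma_1+bs\sigma_3)c$ on $[-s_-,s_+]$. As $s_\pm\to\infty$, the transition probability from one instantaneous eigenvector to the other tends to $\pLZ(a,b)$, locally uniformly in $a\ge0$ and $b>0$.

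Away from narrow crossings we use the adiabatic expansion (see e.g.\ \cite{asy}) to second order. Choose the eigenvectors smoothly, with $\ip{u_l}{\dot u_l}=0$. For a local label $l$, write $u=u_l$, $\Pi=uu^*$ and $R=\sum_{m\ne l}(\mu_m-\mu_l)^{-1}u_mu_m^*$. Set
\begin{gather*}
w_1:=iR\dot u,\qquad w_2:=iR\dot w_1,\qquad\omega_l:=\ip{\dot u}{R\dot u},\\
\Theta_l:=\max\big(\|w_1\|^{1/2},|\omega_l|^{1/3},\|w_2\|^{1/4},\|\dot w_2\|^{1/5}\big).
\end{gather*}

\begin{Lem}\label{lem:adiabatic}
For $\tau'<\tau''$,
\begin{multline*}
\Big\|U(\tau'',\tau')u_l(\tau')-\exp\Big(-\frac iv\int_{\tau'}^{\tau''}(\mu_l-v^2\omega_l)\,d\tau\Big)u_l(\tau'')\Big\|\\
\le\int_{\tau'}^{\tau''}\big(2v^2\Theta_l^5+v^3\Theta_l^7\big)d\tau+\sum_{\tau\in\{\tau',\tau''\}}\big(v\Theta_l(\tau)^2+v^2\Theta_l(\tau)^4\big).
\end{multline*}
\end{Lem}
\begin{proof}
Let $\phi:=u+vw_1+v^2w_2$. We have $(\cH-\mu_l)w_1=i\dot u$, $(\cH-\mu_l)w_2=i(1-\Pi)\dot w_1$, and $\ip u{\dot w_1}=-\ip{\dot u}{w_1}=-i\omega_l$. Therefore
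\[
iv\dot\phi-(\cH-\mu_l+v^2\omega_l)\phi=iv^3\dot w_2-v^3\omega_lw_1-v^4\omega_lw_2.
\]
Apply Duhamel's formula, and replace $\phi$ by $u$ at the two endpoints.
\end{proof}

For an integer $M\ge1$, define
\[
\cE:=\sum_{|l-j|\le M}\int_\cT\big(\eps^4\Theta_l^5+\eps^6\Theta_l^7\big)\,\ind_{\{\min(g_{l-1},g_l)>M\eps\}}\,d\tau.
\]

\begin{Lem}\label{lem:error}
We have $\limsup_N\EE[\cE;\Omega]\le C/M$, with $C$ independent of $M$.
\end{Lem}
\begin{proof}
We use $\ddot\cH=-\cH/N$ and the identities
\begin{gather*}
\dot u=-R\dot\cH u,\qquad\dot\mu_l=\ip u{\dot\cH u},\qquad\dot\Pi=-R\dot\cH\Pi-\Pi\dot\cH R,\\
\dot R=-R(\dot\cH-\dot\mu_l)R+R^2\dot\cH\Pi+\Pi\dot\cH R^2.
\end{gather*}
Each differentiation adds at most one factor $R$. So $w_1,\omega_l,w_2,\dot w_2$ are sums of boundedly many products containing at most $2,3,4,5$ factors $R$, respectively. In these products every $\dot\cH$ or $\ddot\cH$ has $R$, $\Pi$ or $u$ on each side.

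Expand a product with $s$ factors $R$ in the basis $(u_m)$. Every summation index $m$ carries at least one factor $(\mu_m-\mu_l)^{-1}$. The result is thus a combination of monomials of bounded degree in the entries of $V$ and $\ddot\cH$, with coefficients of total modulus at most $\Gamma_l^s$. Given $\cH(\tau)$, the entries of $V$ are Gaussian with bounded variances. On $\{\|\cH(\tau)\|\le3N\}$, Minkowski's inequality therefore gives
\[
\EE[\Theta_l(\tau)^p\mid\cH(\tau)]\le C\Gamma_l(\tau)^p,\qquad p=5,7.
\]

Let $\tilde g_l:=\min(1,\mu_{l+2}-\mu_l,\mu_l-\mu_{l-2})$. On $\Omega$, \eqref{eq:count} gives $\Gamma_l\le1/g_{l-1}+1/g_l+C\vp/\tilde g_l$. By Lemma~\ref{lem:row}(ii), $\PP(\tilde g_l\le x)\le Cx^{\beta+2}$ for $x<1$. If $\min(g_{l-1},g_l)>M\eps$, then $\tilde g_l>\eps$ and $\Gamma_l\le N/\eps$, so $\Omega^c$ is negligible. Together with \eqref{eq:repulsion}, this yields
\[
\EE\big[\Gamma_l^p;\ \min(g_{l-1},g_l)>M\eps\big]\le C(M\eps)^{\beta+1-p}+C\vp^p\eps^{\beta+2-p}.
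\]
Multiply by $\eps^{p-1}L\sqrt N=L\eps^{p-1-\beta}$ and sum over $l$ and $p$. The result is at most $CM^{\beta-3}+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
We prove a statement that contains both parts. Let $T$ be random, and let $\EE^T$ denote conditional expectation given $(A,B)$. Assume that \eqref{eq:Twindow} holds with probability tending to one, and that for every $\delta>0$,
\begin{equation}\label{eq:dephase}
\sup_{|x|\ge\delta}\big|\EE^Te^{ixT/N}\big|\to0\qquad\text{in probability}.
\end{equation}
We claim that
\begin{equation}\label{eq:general}
\big(\xi_N,\EE^TP_N(\cdot\,;T)\big)\Rightarrow(\xi,P_\xi).
\end{equation}
Limits are taken in the order $N\to\infty$, $S\to\infty$, $\eta\downarrow0$, $M\to\infty$.
\medskip

\noindent\emph{Step 1: decomposition of the time interval.} Work on $\cG_\eta$, with $n=M+1$, and assume $\cE\le1$. By Lemma~\ref{lem:error}, this assumption fails with limiting probability at most $C/M$. List the crossings of width at most $M$ with label in $[j-M-1,j+M]$ in order of time, as
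\[
(k_i,\tau_i,a_i,b_i),\qquad i=1,\dots,J,\qquad t_i:=\tau_i/\sqrt N.
\]
By Theorem~\ref{thm:poisson}, $J$ is tight, and the distances between $0,t_1,\dots,t_J,L$ are bounded below in probability.

Let $S>2M/\eta$. By Proposition~\ref{prop:tangent}, each gap $g_k$ under consideration exceeds $M\eps$, except within distance $2M\eps/\eta$ of a time $\tau_i$ with $k_i=k$. By the definition of $\cE$, we can therefore choose times $\tau_i^\pm$, independent of $T$, with
\begin{equation}\label{eq:ends}
S\eps\le\pm(\tau_i^\pm-\tau_i)\le2S\eps,\qquad\sum_{|l-j|\le M}\big(\eps\Theta_l(\tau_i^\pm)\big)^5\le\frac1S.
\end{equation}
Call $[\tau_i^-,\tau_i^+]$ the $i$th window.

Between windows, apply Lemma~\ref{lem:adiabatic} to all levels with $|l-j|\le M$. Within the $i$th window, apply it to those other than $k_i,k_i+1$. The sum of all these errors is at most
\[
C\cE+CJMS^{-2/5}+o_\PP(1).
\]
Here the boundary terms at $\tau_i^\pm$ are bounded by \eqref{eq:ends}. Those at $0$ and $L\sqrt N$ tend to zero in probability, because $\Theta_l/\vp$ is tight at a fixed time, by the proof of Lemma~\ref{lem:error}. On the intervals used, H\"older's inequality gives
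\[
v\int|\omega_l|\,d\tau\le C\eps^2(L\sqrt N)^{2/5}(\eps^{-4}\cE)^{3/5}\le CN^{2/5}.
\]
So, under \eqref{eq:Twindow}, the phases $v\int\omega_l$ can be evaluated at $T_N$ with error $o(1)$.

It remains to treat the levels $k_i,k_i+1$ in the $i$th window. Apply Lemma~\ref{lem:two} at $\tau_i$. If $iv\dot c=F^*\cH Fc$, then $(iv\partial_\tau-\cH)Fc=iv\dot Fc$. The two-level equation therefore describes the evolution across the window with error at most $\int\|\dot F\|\le CS\vp^3\eps^{1/4}\to0$.

Its scalar part gives the phase of the mean energy $(\mu_{k_i}+\mu_{k_i+1})/2$. By \eqref{eq:linear}, in the variable $s=(\tau-\tau_i)/\eps$ and in a suitable fixed basis, its traceless part is the Landau--Zener equation with parameters $(a_i,b_i)$, up to $o(1)$. The propagator of the traceless part changes by $o(1)$ when $T$ is replaced by $T_N$. In the eigenbases at $\tau_i^\pm$, it is then a $2\times2$ unitary matrix $G_i$ that does not depend on $T$. The off-diagonal entries of $G_i$ have squared modulus $\pLZ(a_i,b_i)$, up to an error that vanishes as $N\to\infty$ and then $S\to\infty$.
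\medskip

\noindent\emph{Step 2: the sum over histories.} Apply these phases and the matrices $G_i$ in order to $u_j(0)$. After each window, delete any component on a level with $|l-j|>M$. The resulting vector is
\[
\widetilde\psi=\sum_z\alpha_z\,e^{-iT\Phi_z/N}\,u_{z_J}(L\sqrt N).
\]
The sum is over histories $z=(z_0,\dots,z_J)$ in $[j-M,j+M]$ with $z_0=j$, such that $z_i=z_{i-1}$ or $\{z_{i-1},z_i\}=\{k_i,k_i+1\}$. The amplitude $\alpha_z$ is a phase times a product of entries of the $G_i$. The action is $\Phi_z=\int_0^L\mu_{z(t)}\,dt$, where $z(t)=z_i$ between $t_i$ and $t_{i+1}$; the mean energy is used instead while $z$ is on the crossing pair in a window. Neither $\alpha_z$ nor $\Phi_z$ depends on $T$.

There are at most $J$ deleted components, and their squared norms add up to $1-\|\widetilde\psi\|^2$. Let $\psi:=U(L\sqrt N,0)u_j(0)$. Telescoping and the Cauchy--Schwarz inequality give, uniformly under \eqref{eq:Twindow},
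\begin{equation}\label{eq:approx}
\|\psi-\widetilde\psi\|\le C\cE+CJMS^{-2/5}+\big(J(1-\|\widetilde\psi\|^2)\big)^{1/2}+o_\PP(1).
\end{equation}

\noindent\emph{Step 3: removal of interference.} By the last statement of Lemma~\ref{lem:LLN},
\[
\Phi_z-\Phi_{z'}=\frac1\rho\sum_{i=1}^J\big[(z_i-z_{i-1})-(z_i'-z_{i-1}')\big](L-t_i)+o_\PP(1).
\]
For $z\ne z'$, the coefficients in brackets are integers in $[-2,2]$, not all zero. Given their number, the limiting Poisson times have a joint density. So $\min_{z\ne z'}|\Phi_z-\Phi_{z'}|$ is bounded away from zero in probability. By \eqref{eq:dephase},
\begin{equation}\label{eq:diag}
\EE^T\big|\ip{u_{j+m}(L\sqrt N)}{\widetilde\psi}\big|^2=\sum_{z:\,z_J=j+m}|\alpha_z|^2+o_\PP(1).
\end{equation}

Let $P_\xi^M(m)$ be the conditional probability, given $\xi$, that the walk using only points with $a\le M$ stays in $[-M,M]$ and ends at $m$. By Step 1, the sum in \eqref{eq:diag} equals $P_{\xi_N}^M(m)$, up to an error that vanishes as $N\to\infty$ and then $S\to\infty$. Also, $(\xi_N,P_{\xi_N}^M)\Rightarrow(\xi,P_\xi^M)$ by Theorem~\ref{thm:poisson} and the continuous mapping theorem.

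Now let $M\to\infty$. The walk $Z$ makes finitely many jumps, so $\EE\|P_\xi^M-P_\xi\|_1\to0$. Leaving $[-M,M]$ takes more than $M$ jumps, so
\[
\EE\big(1-\|P_\xi^M\|_1\big)\le(2rL)^M/M!.
\]
The limit in law of $J$ has mean $O(M^3)$. By \eqref{eq:diag}, $J\,\EE^T(1-\|\widetilde\psi\|^2)$ therefore tends to zero in probability in our order of limits. By \eqref{eq:approx} and Lemma~\ref{lem:error}, so does $\EE^T\|\psi-\widetilde\psi\|$. The squared moduli of the coordinates of $\psi$ and $\widetilde\psi$ differ in $\ell^1$ by at most $2\|\psi-\widetilde\psi\|$. This proves \eqref{eq:general}.
\medskip

\noindent\emph{Step 4: the choice of $T$.} For (i), take $T$ independent of $(A,B)$ and uniform on $[T_N,T_N+\Delta_N]$. Then \eqref{eq:Twindow} holds, and the supremum in \eqref{eq:dephase} is at most $2N/(\delta\Delta_N)$.

For (ii), the necessary randomness is already in the ensemble. Let
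\[
\Upsilon^2:=\frac{\tr(A^2+B^2)}{2N+2}.
\]
Then $N(N+1)\Upsilon^2$ is chi-square with $N(N+1)$ degrees of freedom, and $\Upsilon$ is independent of $(A,B)/\Upsilon$. Let $\Upsilon'$ be an independent copy of $\Upsilon$, and take $T:=T_N\Upsilon'/\Upsilon$. The pair $(A,B)\Upsilon'/\Upsilon$ has the law of $(A,B)$. Scaling $(A,B)$ has the same effect in \eqref{eq:schr} as scaling $T$, and it does not change the eigenvectors. Hence
\[
\EE P_N(m;T_N)=\EE P_N(m;T).
\]
By Stirling's formula and Scheff\'e's lemma, $N(\Upsilon'-1)$ converges in total variation to a nondegenerate Gaussian law. This gives \eqref{eq:Twindow}. It also gives \eqref{eq:dephase}: the quantity $|\EE^Te^{ixT/N}|$ is the modulus of the characteristic function of $N(\Upsilon'-1)$ at $xT_N/(N^2\Upsilon)$, and $T_N/N^2\to\infty$ for $\beta=1$. So (ii) follows from \eqref{eq:general}.
\end{proof}

\begin{Rem}
The limiting survival probability $e^{-2rL}I_0(2rL)$ tends to one as $\theta\downarrow0$ and to zero as $\theta\to\infty$. In this sense, adiabaticity of a bulk state is lost at $T\asymp N^{5/2}$ for the GOE and at $T\asymp N^2$ for the GUE. As $\theta\to\infty$, $Z_L/\sqrt{2rL}$ converges to a standard Gaussian. Letting $N\to\infty$ and then $\theta\to\infty$ therefore gives diffusion of the level index with Wilkinson's constant \eqref{eq:rate}.
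\end{Rem}

\end{document}
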